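# Finite Time Blow Up for Schrödinger Maps into a Negatively Curved Kähler Manifold in two space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the large data Cauchy problem for the energy critical Schrödinger map system when the target has negative curvature. We construct a complete simply connected Kähler manifold of complex dimension four, with pinched negative sectional curvature and bounded geometry, and a smooth radial solution with rapidly decreasing initial data which blows up in finite time. All the energy concentrates at one point, at the pseudoconformal rate. The blow up profile is a time periodic solution, so that scattering fails as well. In contrast with wave maps and with the harmonic map heat flow, negative curvature therefore does not ensure global regularity in the critical dimension.

MS Classification: Primary 35B44. Secondary 35Q55, 35B40, 53C55.

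Key words: Schrödinger maps, blow up, negative curvature, pseudoconformal inversion.

## 1. Introduction

This paper is about large solutions of the Schrödinger map (SM) system in space dimension 2,
$$\partial_tu=J\,D_j\partial_ju .\tag{1.1}$$
Here $u$ takes values in a Kähler manifold $(N,g,J)$, $D$ is the covariant derivative along $u$, and repeated indices are summed. The energy $\frac12\int g(\partial_ju,\partial_ju)\,dx$ is conserved and scale invariant. Smooth data give rise to unique smooth local solutions [7], [14].

For $N=S^2$, the derivatives of $u$ in a Coulomb frame satisfy the modified Schrödinger map system. Ginibre and Velo [9] analysed that system by a pseudoconformal inversion. They obtained small global solutions and solutions with prescribed behaviour at infinity in time. They left aside the global Cauchy problem for large data and the classification of all asymptotic behaviours. For a general target, those two questions take the following form.

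**Problem 1.** Decide for which targets every smooth solution of finite energy is global.

**Problem 2.** Decide whether global solutions are described for large times by free waves and harmonic maps.

Small solutions are global for $S^2$ [1] and for compact Kähler targets [13]. For $S^2$, radial solutions are global [10], and so are equivariant ones below the energy of the harmonic maps [2]. Blow up occurs above that energy [15], [18], [11], in each case by concentration of a harmonic map. Wei [23] and Chung and Han [6] recently found travelling solitary waves below that energy. Those solutions are global, and they owe their existence to the positive curvature of the sphere.

Negative curvature is regarded as the defocusing case. It excludes harmonic maps of finite energy, and it gives global regularity for the heat flow [8] and for wave maps in dimension $2+1$ [12], [20]. Equivariant Schrödinger maps into the hyperbolic plane are global and scatter at every energy [3], and the same is expected without symmetry. See [22] for a survey of the conjectures. To our knowledge, no blow up was known for (1.1) in dimension 2 for any target without harmonic spheres, and no solitary wave for any target of negative curvature.

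We show that both problems have a negative answer for a target of negative curvature. **There is a complete simply connected Kähler manifold with pinched negative sectional curvature for which (1.1) has a smooth solution of finite energy blowing up in finite time, as well as a nonconstant time periodic solution of finite energy.** The precise statement is Proposition 2.1. The target is noncompact, has complex dimension 4, and is adjusted to the solution on a compact set. The case of the hyperbolic plane is not decided here.

The idea of adjusting an equation to a singular solution, after solving its conservation laws, is taken from Tao's work on supercritical defocusing systems [21]. That work, like the defocusing blow up of [16], depends on supercriticality. Here the problem is critical, and the sign of the curvature allows only very small adjustments. The blow up law is that of the pseudoconformal image of a standing wave of the mass critical Schrödinger equation [24]. The reference metric comes from Calabi's construction [5], on a domain of the type studied in [4].

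Section 2 explains the construction and states the result. Section 3 treats the reference metric. Section 4 provides exact solutions near infinity and near the origin, and Section 5 provides an approximate solitary wave. The pieces are joined in Section 6.

## 2. Heuristics and formal computations

We take for $N$ a domain of $\mathbb C^4$, with points $\zeta=(Z,w)\in\mathbb C^3\times\mathbb C$. With a real function $K$ we associate
$$g_K(X,Y)=\mathrm{Re}\,K_{a\bar b}X^a\bar Y^b=\tfrac14\big(D^2K(X,Y)+D^2K(JX,JY)\big),\qquad \alpha_K=-\tfrac14\,dK\circ J,\tag{2.1}$$
so that $d\alpha_K(X,Y)=g_K(JX,Y)$. If $g_K$ is positive definite, its Christoffel symbols are given by $K_{d\bar b}\Gamma^d_{ac}=K_{ac\bar b}$. We call $K$ *toric* if it depends only on the moduli of the four coordinates.

We look for a solution on $-\varepsilon\le t<0$ of the form
$$u(t,x)=\Phi(\theta,y,\beta),\qquad \theta=1/|t|,\quad y=|x|/|t|,\quad \beta=|t|/\varepsilon,\tag{2.2}$$
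with $\Phi$ periodic in $\theta$ and smooth up to $\beta=0$. Then $t^2\partial_t$ becomes $V=\partial_\theta+\varepsilon\beta(y\partial_y-\beta\partial_\beta)$. From now on $\Delta=\partial_y^2+y^{-1}\partial_y$. The system (1.1) says that the covector $\mathcal E_K$ defined by
$$\mathcal E_K(Y)=\mathrm{Re}\,\Big\{\big(K_{a\bar b}\,(iV\Phi^a+\Delta\Phi^a)+K_{ac\bar b}\,\Phi_y^a\Phi_y^c\big)\bar Y^b\Big\}\tag{2.3}$$
vanishes. For given $\Phi$, this equation is linear in $K$.

Let $\mu$ be a large integer. We take
$$\Phi=e^{i\theta\Lambda+i\beta\Lambda'}\,\Psi(y,\beta),\qquad \Lambda=\mathrm{diag}(9,4,1,-\mu),\quad \Lambda'=\mathrm{diag}(\lambda_1,\lambda_2,0,0),\tag{2.4}$$
with $\lambda_1^2+\lambda_2^2\le1$. For toric $K$ the equation becomes
$$\Delta\Psi+\Gamma(\Psi_y,\Psi_y)-\Lambda\Psi+i\varepsilon\beta(y\Psi_y-\beta\Psi_\beta)+\varepsilon\beta^2\Lambda'\Psi=0 .\tag{2.5}$$
For $\varepsilon=0$ this is the equation of a solitary wave $e^{it\Lambda}\Psi(|x|)$, namely
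$$\Delta\Psi+\Gamma(\Psi',\Psi')=\Lambda\Psi=\nabla H(\Psi),\qquad H(\zeta)=\tfrac14\,dK(\Lambda\zeta).\tag{2.6}$$

A solution of (2.6) which is regular at $y=0$ and decays at infinity satisfies $\int H(\Psi)\,y\,dy=0$. Decay requires positive eigenvalues of $\Lambda$, so that $H>0$ for large $y$. Hence $H$ must change sign along the solution.

In the variable $s=-\log y$, (2.6) is the geodesic equation with a force $y^2\nabla H$, which is negligible over long ranges of $s$. We thus want a geodesic which leaves the origin inside $\{w=0\}$ and along which $H$ later becomes so negative that the force stops the motion. In complex hyperbolic space, $H$ has constant sign on each geodesic issuing from the origin. We use instead a metric in which $\{w=0\}$ is almost flat, while neighbouring geodesics move away from it comparatively fast. A displacement $w=O(\mu^{-A})$ is then amplified enough to change the sign of $H$. A small change of $K$ near the stopping point removes the remaining transverse momentum. This gives a solitary wave up to an error which is much smaller than the curvature.

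For small $\varepsilon$ we then solve (2.5) exactly for $y\le2$ and for $y\ge1$, and join the two solutions. The error is cancelled by a second change of $K$. The factor $e^{i\beta\Lambda'}$ serves as a clock. It spreads the times $0<|t|\le\varepsilon$ over an arc of fixed length in $N$, so that this change of $K$ can depend on time and still have small derivatives.

The result is as follows.

**Proposition 2.1.** *There exist a contractible domain $N\subset\mathbb C^4$ containing $0$, a complete smooth Kähler metric $g$ on $N$, a diagonal integer matrix $\Lambda$ and $\varepsilon>0$ with the following properties.*

*(1) The sectional curvature of $g$ lies between two negative constants, and all covariant derivatives of the curvature tensor are bounded.*

*(2) The system (1.1) has a smooth radial solution on $[-\varepsilon,0)\times\mathbb R^2$ of the form*
$$u(t,x)=e^{i\Lambda/|t|}\,Q(x/|t|,|t|),$$
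*where $Q\in C^\infty(\mathbb R^2\times[0,\varepsilon],N)$ tends to $0$ exponentially at spatial infinity with all its derivatives, and $Q(\cdot,0)$ is not constant. In particular $u(-\varepsilon)$ belongs to the Schwartz class and $u$ stays in a compact subset of $N$. When $t\to0$, $\|\nabla u(t)\|_\infty$ is of order $1/|t|$, and the energy density converges to $E\delta_0$, where $E>0$ is the energy of $u$.*

*(3) The function $e^{it\Lambda}Q(x,0)$ is a nonconstant time periodic solution of (1.1) with finite energy.*

**Remark 2.1.** The metric coincides with the explicit metric (3.2) outside a compact set. We make no claim of stability under perturbations of the data or of the metric.

The parameters are chosen in the following order: an absolute exponent $A$, then $\mu$, a regularization parameter $\delta$, the matrix $\Lambda'$, and finally $\varepsilon$. The reference metric is studied in Lemma 3.1. The exact solutions are given by Lemmas 4.1 and 4.2, and the approximate solitary wave by Proposition 5.1. The final change of $K$ is made in Lemmas 6.1 and 6.2.

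## 3. Notation and preliminary estimates

The notation $o(1)$ refers to $\mu\to\infty$. It is uniform in a parameter $c\in I=[1.9,\,2.1]$. We also write $\Lambda$ and $\Lambda'$ for the restrictions of those matrices to $\mathbb C^3$. Let $\mathcal K_0,\mathcal K_1$ be the Macdonald functions and
$$Z^\flat_j(y)=3^{-1/2}\,\mathcal K_0(\Lambda_j^{1/2}y),\qquad j=1,2,3 .\tag{3.1}$$
These functions are positive and strictly decreasing, and $\Delta Z^\flat=\Lambda Z^\flat$. Moreover $-y\partial_yZ^\flat\to3^{-1/2}(1,1,1)$ when $y\to0$. We recall that $\mathcal K_1/\mathcal K_0$ is decreasing.

Let $K_B=-\mu^2\log(1-|Z|^2/\mu^2)$. It defines a complex hyperbolic metric $g_B$ on the ball $|Z|<\mu$, with
$$\Gamma_B(X,X)=2(\mu^2-|Z|^2)^{-1}(\bar Z\cdot X)X .$$
We put $\sigma=\log|w|^2+K_B/\mu$ and
$$N=\{|Z|<\mu,\ e^\sigma<1\},\qquad K^0=K_B+F(\sigma),\qquad F(\sigma)=-\log(1-e^\sigma).\tag{3.2}$$
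Define $\rho=F'(\sigma)=\sinh^2n$ and $\tau=1+\rho/\mu$. Then $F''=\rho(1+\rho)$, and the metric of $K^0$ is
$$g^0=\tau g_B+\rho(1+\rho)|\partial\sigma|^2 .\tag{3.3}$$
The domain $N$ is star shaped.

**Lemma 3.1.** *The metric $g^0$ is complete and satisfies part (1) of Proposition 2.1. Where $\rho\le1$, its sectional curvature is at most $-C^{-1}\mu^{-2}$, with $C$ independent of $\mu$.*

**Proof.** Completeness follows from $g^0\ge g_B+dn^2$. An automorphism of the ball changes $K_B$ by $2\,\mathrm{Re}\,f$, with $f$ holomorphic. Multiplying $w$ by $e^{-f/\mu}$ extends it to an isometry of $g^0$ preserving $\sigma$. It therefore suffices to compute at $Z=0$ and, by continuity, for $w\ne0$.

Take $\log w$ as the coordinate with index $0$. With coefficients evaluated at $\sigma=\log|w|^2$, we have
$$K^0=F+\tau|Z|^2+(2\mu^2)^{-1}\big(\tau+\rho(1+\rho)\big)|Z|^4+O(|Z|^6).$$
Let $R_{a\bar bc\bar d}=K_{ac\bar b\bar d}-K^{\bar pq}K_{ac\bar p}K_{q\bar b\bar d}$. In a unitary frame its nonzero components are, up to symmetry,
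$$R_{0\bar00\bar0}=2,\qquad R_{0\bar0j\bar k}=a\,\delta_{jk},\qquad R_{i\bar jk\bar l}=b\,(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}),$$
where
$$a=\frac{\mu+2\mu\rho+\rho^2}{(\mu+\rho)^2},\qquad b=\frac{\tau+\rho+\rho^2}{(\mu+\rho)^2}.$$
We have
$$0<a\le\frac{1+2\rho}{\mu+\rho},\qquad 4b\ge\frac{(1+2\rho)^2+3}{(\mu+\rho)^2},\tag{3.4}$$
and in particular $a^2<4b$.

For orthonormal real vectors $X,Y$, let $\gamma^{a\bar b}=-i(X^a\bar Y^b-Y^a\bar X^b)$. Let $\gamma'$ be the $3\times3$ block of $\gamma$ and $T$ the trace of $\gamma'$. Then $|\gamma|^2\ge2$, and $|\gamma'|^2\ge T^2$ by the Schwarz inequality. The sectional curvature of the plane $(X,Y)$ is $-\frac12$ times
$$R_{a\bar bc\bar d}\gamma^{a\bar b}\gamma^{c\bar d}=2\big(\gamma_{00}^2+a\gamma_{00}T+bT^2\big)+2a\sum_j|\gamma_{0j}|^2+b\big(|\gamma'|^2-T^2\big).$$
This is positive because $a^2<4b$. (The same criterion appears for positive curvature in [25].) For $\rho\le1$, (3.4) gives $a^2\le3b$, while $a\ge C^{-1}\mu^{-1}$ and $b\ge C^{-1}\mu^{-2}$. This yields the last statement.

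Finally, fix $\mu$ and put $Z=(\mu/\rho_0)^{1/2}\xi$ and $\log w=\omega/\rho_0$. When $\rho_0\to\infty$, $K^0-\log\rho_0$ converges with all derivatives to the complex hyperbolic potential $-\log(-2\,\mathrm{Re}\,\omega-|\xi|^2)$. Since the local geometry depends only on $\rho$, this gives the uniform bounds. ∎

For toric $K$, the equation (2.6) preserves real values. On $N\cap\mathbb R^4$ we use the signed coordinate $n$ defined by $\tanh n=w\,e^{K_B/2\mu}$. For $K^0$ we have there
$$g^0=\tau g_B+dn^2,\qquad H=\tau H_B-\mu\rho/2,\qquad H_B=\frac{Z\cdot\Lambda Z}{2(1-|Z|^2/\mu^2)} .$$
With a dot denoting the derivative in $s=-\log y$, (2.6) becomes
$$\frac d{ds}(\tau\dot Z)=-\frac{2Z\cdot\dot Z}{\mu^2-|Z|^2}\,\tau\dot Z+y^2\tau\Lambda Z,\tag{3.5}$$
$$\ddot n=\sinh n\cosh n\,\Big(\mu^{-1}g_B(\dot Z,\dot Z)-y^2(\mu-2H_B/\mu)\Big).\tag{3.6}$$
For any toric $K$, at points with positive coordinates, we can also use the variables $\xi^a=\log\zeta^a$. Then (2.6) reads
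$$\partial_a\partial_bK\,(\Delta\xi^b-\Lambda^b)+\tfrac12\,\partial_a\partial_b\partial_cK\;\xi^b_y\xi^c_y=0,\tag{3.7}$$
where $\Lambda$ is regarded as a constant vector. This form is invariant under affine changes of $\xi$.

## 4. The equation near infinity and near the origin

In this section we solve (2.5) on two overlapping ranges of $y$. We begin with the exterior one.

**Lemma 4.1.** *Let $K=K^0$, with $\mu$ large, and let $c\in I$.*

*(1) There is a real solution $\Psi^e=(Z^e,0)$ of (2.6) on $[\mu^{-2},\infty)$, depending continuously on $c$. The difference $Z^e-cZ^\flat$ is $o(1)$ uniformly on that interval, and so is $y\partial_y(Z^e-cZ^\flat)$. On $[1,2]$ all derivatives of the difference are $o(1)$.*

*(2) For small $\varepsilon>0$ there is a solution $\Psi^e_\varepsilon\in C^\infty([1,\infty)\times[0,1])$ of (2.5), all of whose derivatives are $O(e^{-y/4})$. When $\varepsilon\to0$, each derivative of $\Psi^e_\varepsilon-\Psi^e$, multiplied by $e^{y/4}$, tends to zero uniformly.*

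**Proof.** We set $\Psi=(e^{-i\varepsilon\beta y^2/4}v,0)$. Then (2.5) becomes
$$(\Lambda-\Delta+i\varepsilon\beta^2\partial_\beta)v=\varepsilon(\beta^2\Lambda'-i\beta)v+\mathcal N(v),\tag{4.1}$$
where
$$\mathcal N(v)=\frac{2(v^*\cdot v_1)v_1}{\mu^2-v^*\cdot v},\qquad v_1=\partial_yv-\tfrac i2\varepsilon\beta yv,\qquad v^*(\beta)=\overline{v(\bar\beta)} .$$
We solve this equation for complex $\beta$ in the disc $\mathbb D=\{\mathrm{Re}(1/\beta)>1/2\}=\{|\beta-1|<1\}$.

For $r\ge0$ define $\beta_r$ by $1/\beta_r=1/\beta+i\varepsilon r$. The disc is invariant under $\beta\mapsto\beta_r$. A right inverse of the operator on the left of (4.1) is given in terms of the heat semigroup of $\mathbb R^2$ by
$$(\mathcal Rf)(\beta)=\int_0^\infty e^{r(\Delta-\Lambda)}f(\beta_r)\,dr ,$$
as one sees by integrating $\partial_r\big(e^{r(\Delta-\Lambda)}f(\beta_r)\big)$.

Let $Y_0$ be the space of continuous radial functions on $\mathbb R^2$ with norm $\sup e^{y/2}|v|$. Let $Y_1$ be the space of $C^1$ radial functions with norm $\sup e^{y/2}(|v|+|\nabla v|)$. Since $\Lambda\ge1$, the Gaussian kernel gives
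$$\|e^{r(\Delta-\Lambda)}\|_{Y_0\to Y_1}\le C(1+r^{-1/2})e^{-r/2}.$$
Let $\mathcal A^k(Y_l)$ be the space of holomorphic functions from $\mathbb D$ to $Y_l$ with norm $\sum_{j\le k}(j!)^{-1}\sup_{\mathbb D}\|\partial_\beta^jv\|$. Product estimates in these norms have constants independent of $k$.

We have $\partial_\beta\beta_r=(1-i\varepsilon r\beta_r)^2$ and $|\beta_r|\le2$. Composition with $\beta_r$ therefore has norm at most $1+C_k\varepsilon r(1+\varepsilon r)^{C_k}$ on $\mathcal A^k$. Hence, for $\varepsilon\le\varepsilon_k$, $\mathcal R$ maps $\mathcal A^k(Y_0)$ to $\mathcal A^k(Y_1)$ with a bound independent of $k$.

Choose a real smooth radial function $S$, supported in $y\le1/2$, such that $(\Lambda-\Delta)^{-1}S=Z^\flat$ for $y\ge1/2$. Consider the equation
$$v=\mathcal R\big(cS+\varepsilon(\beta^2\Lambda'-i\beta)v+\mathcal N(v)\big).\tag{4.2}$$
For $\varepsilon\le\varepsilon_k$, the right hand side is a contraction with constant $O(\varepsilon+\mu^{-2})$ on a ball of $\mathcal A^k(Y_1)$ whose radius is an absolute constant. The fixed point solves (4.1) for $y\ge1/2$.

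For $\varepsilon=0$ the fixed point $v^0$ is real, independent of $\beta$, and within $O(\mu^{-2})$ of $c(\Lambda-\Delta)^{-1}S$. It defines $Z^e$ for $y\ge1$. On functions independent of $\beta$, $\mathcal R$ does not depend on $\varepsilon$. Therefore $v-v^0=O(\varepsilon)$ in $\mathcal A^k(Y_1)$.

We next prove smoothness at $\beta=0$ for fixed $\varepsilon\le\varepsilon_0$. For $0<\kappa<1$, the function $v(\kappa\beta)$ solves (4.2) with $(\varepsilon,\Lambda')$ replaced by $(\kappa\varepsilon,\kappa\Lambda')$. If $\kappa\varepsilon\le\varepsilon_k$, it belongs to $\mathcal A^k(Y_1)$, by uniqueness in the ball of $\mathcal A^0(Y_1)$. Hence $v\in C^\infty([0,1],Y_1)$. Higher derivatives in $y$ are obtained from (4.1). This proves (2).

Finally we continue $Z^e$ to $0\le s\le2\log\mu$ by (3.5) with $\tau=1$. That equation has the form
$$\ddot Z=e^{-2s}\Lambda Z+O(\mu^{-2}|Z||\dot Z|^2).$$
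The solutions of its linear part grow at most linearly, with bounded derivatives. By the Duhamel formula, $Z^e-cZ^\flat$ and its derivative in $s$ are $O(\mu^{-2}(\log\mu)^C)$ on that interval. This proves (1). ∎

The interior solution comes from a form of the Cauchy–Kowalewski theorem (compare [17]).

**Lemma 4.2.** *Let $\Psi^i$ be a solution of (2.6) on $[0,2]$, regular at $y=0$, for a toric Kähler potential which is real analytic near the range of $\Psi^i$. For small $\varepsilon$, (2.5) has a solution $\Psi^i_\varepsilon$ on $[0,2]\times[0,1]$ which is smooth as a radial function on $\mathbb R^2$ and in $\beta$. It converges to $\Psi^i$ with all derivatives when $\varepsilon\to0$.*

**Proof.** For $f=\Psi-\Psi^i$, regarded as a vector of $\mathbb R^8$, the equation takes the form
$$\Delta f=\mathcal F(y,f,f_y)+\varepsilon\,\mathcal G(y,\beta,f,f_y)+\varepsilon\beta^2J\partial_\beta f .\tag{4.3}$$
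Here $\mathcal F$ is analytic in $(f,f_y)$ near zero, uniformly in $y$, and vanishes at zero. The function $\mathcal G$ is polynomial in $\beta$ and affine in $(f,f_y)$. We invert $\Delta$ by
$$f_y(y)=y^{-1}\int_0^y\eta\,\Delta f\,d\eta,\qquad f(0)=0 .$$
We work with power series $f=\sum f_j(y)\beta^j$ and with the norm
$$\|f\|=\sum_j\ \sup_{0\le y\le2}e^{(3-y)j-Ly}\big(|f_j|+|f_j'|\big),\qquad L\ge1 .$$
Inverting $\Delta$ gains a factor $2/(L+j)$ on the $j$-th coefficient. The last term of (4.3) therefore contributes an operator of norm $O(\varepsilon)$. On a ball of radius $r$, the first term contributes a Lipschitz constant at most $C/L+C_Lr$.

Taking $L$ large, then $r$ small and finally $\varepsilon$ small, we obtain a fixed point with $\|f\|=O(\varepsilon)$. It is analytic in $|\beta|<e$. Smoothness in space and convergence of all derivatives follow from elliptic regularity in $\mathbb R^2$. ∎

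## 5. The approximate solitary wave

**Proposition 5.1.** *Let $A$ be sufficiently large. For all large $\mu$ there exist $c\in I$, a toric function $K_c\in C_0^\infty(N)$ supported in $\{|Z|\ge\log\mu\}$, and a real solution $\Psi^i=(Z,w)$ of (2.6) on $[0,2]$ for the potential $K^0+K_c$, regular at $y=0$, with the following properties.*

*(1) $K^0+K_c$ defines a Kähler metric of negative sectional curvature.*

*(2) $\|\Psi^i-\Psi^e\|_{C^k([1,2])}=O(\mu^{C_k-A})$ for each $k$, where $C_k$ does not depend on $A$.*

*(3) $Z=cZ^\flat+o(1)$ on $[\mu^{-2},2]$, and $|Z|\ge\log\mu$ on $[0,\mu^{-2}]$.*

**Proof.** For $c\in I$ we solve (3.5), (3.6) with the following data at $y_0=\mu^{-2}$:
$$Z=Z^e,\qquad\dot Z=\dot Z^e,\qquad n=\mu^{-A},\qquad\dot n=0 .$$

*Step 1. The range $y_0\le y\le2$.* Suppose that $|n|+|\dot n|\le\mu^{-1}$ and that $(Z,\dot Z)$ is within distance $1$ of $(Z^e,\dot Z^e)$. Then (3.6) gives
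$$n''+y^{-1}n'+\mu n=O(y^{-2})\,n .$$
The quantity $q_0=n'^2+(\mu+y^{-2})n^2$ thus satisfies $q_0'\le Cq_0/y$. It follows that $|n|+|n'|\le\mu^{C-A}$, with an absolute constant $C$.

The equation (3.5) differs from that of $Z^e$ by the term $\tau^{-1}\dot\tau\dot Z$. Its Lipschitz constant is bounded, and the interval in $s$ has length $O(\log\mu)$. By Gronwall's inequality, $Z-Z^e$ and its derivative are $O(\mu^{C-A})$, with a larger absolute $C$. For large $A$ these bounds improve the assumptions, and therefore hold on the whole range. Differentiating the equations gives (2).

*Step 2. The flight.* We now let $s$ increase from $2\log\mu$. Put $m=\mu y^2\rho$, and consider an interval on which $s\le\mu^{3/5}$ and $m\le3/4$. There $y^2\tau\le2\mu^{-2}$. As long as $|\tau\dot Z|\le3$, we have $|Z|=O(\mu^{3/5})$, and the right hand side of (3.5) is $O(\mu^{-7/5})$. Hence
$$\tau\dot Z=3^{-1/2}c\,(1,1,1)+o(1)\tag{5.1}$$
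on the whole interval. In particular each $Z_j$ increases. Furthermore $H_B=o(\mu^2)$, and (3.6) becomes
$$\ddot n=\sinh n\cosh n\,\Big((c^2+o(1))\,\mu^{-1}\tau^{-2}-(1+o(1))\,\mu y^2\Big).\tag{5.2}$$

While $\tau\le\mu^{1/2}$, we have $m\le\mu^{-3/2}$, and the second term of (5.2) is negligible compared with the first, since $\mu y^2\le\mu^{-3}$. Thus $\ddot n=-\frac12(c^2+o(1))\,\partial_n\tau^{-1}>0$, and
$$\dot n^2=(c^2+o(1))\,(\tau_0^{-1}-\tau^{-1}),$$
where $\tau_0$ is the initial value of $\tau$. We integrate $dn/\dot n$. The range $n\le1$ takes a time of order $A\mu^{1/2}\log\mu$, and the remaining range takes a time $O(\mu^{1/2})$. Therefore $\tau$ reaches $\mu^{1/2}$ at a time $s_1$ of order $\mu^{1/2}\log\mu$. At that time $\dot n=c+o(1)$ and $m=o(1)$.

For $s\ge s_1$ we have
$$\ddot n=O(\tau^{-1})-(1+o(1))\,m,\qquad \dot m=2(\dot n\coth n-1)\,m .$$
As long as $1.1\le\dot n\le3$, both $\tau$ and $m$ grow exponentially. Hence $\int\tau^{-1}ds=o(1)$ and $\int m\,ds=O(1)$, and we obtain
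$$(\dot n-1)^2+m=(c-1)^2+o(1).\tag{5.3}$$
Since $(c-1)^2\ge0.81$ and $m\le3/4$, this keeps $\dot n$ between $1.2$ and $2.2$.

Consequently $m$ reaches $3/4$ transversally, at a time $s_*=O(s_1)$, which is less than $\mu^{3/5}$. We mark values at that time by a star. They are continuous in $c$ and satisfy
$$\rho_*\ge e^{\sqrt\mu},\qquad \log\mu\le Z_{*j}=O(\mu^{3/5}),\qquad \dot n_*=1+\big((c-1)^2-\tfrac34\big)^{1/2}+o(1).\tag{5.4}$$

*Step 3. The stopping region.* We use (3.7), after the following affine change of $\xi$. Let $q\in\mathbb R^3$ be an affine function of $(\log Z_j)$ which vanishes at $Z_*$ and satisfies $|dq|^2=(\rho_*/\mu)g_B$ there. We define it through the positive square root of the matrix of $g_B$, so that it is continuous in $c$. Let $p$ be the first order Taylor polynomial, in the variables $\xi$, of $-\rho_*\sigma$ at the point $(Z_*,w_*)$.

In those variables $g_B=\frac14D^2K_B$. By (5.4), $\rho_*$ exceeds every power of $\mu$, and Taylor's formula gives $-\rho_*\sigma=p-2|q|^2+o(1)$. Hence, up to an additive constant,
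$$K^0\longrightarrow K^\infty=-\log(p-2|q|^2)\tag{5.5}$$
with all derivatives, locally uniformly in $\{p>2|q|^2\}$. The limit is a complex hyperbolic potential. Indeed, if $p=\mathrm{Re}\,P$ and $q=\mathrm{Re}\,P'$, then $p-2|q|^2=\mathrm{Re}(P-P'\cdot P')-|P'|^2$.

We replace $y$ by $y_*y$, which multiplies $\Lambda$ by $y_*^2$. Since $\mu y_*^2\rho_*=3/4$, the vector $y_*^2\Lambda$ tends to $(3/2,0)$ in the coordinates $(p,q)$. By (5.1) and (5.4), the solution of Step 2 has the following data at the new point $y=1$:
$$p=1+o(1),\quad q=0,\quad p'=2+2\big((c-1)^2-\tfrac34\big)^{1/2}+o(1),\quad q'=o(1).\tag{5.6}$$

Fix $h\in C_0^\infty((1/2,3/4))$ with $h\ge0$ and $h\ne0$. Fix also an even cut off function $\chi(q)$, equal to $1$ near $0$ and supported in $|q|<1/4$. For small $e\in\mathbb R^3$ we take
$$K_c=(e\cdot q)\,h(p)\,\chi(q),$$
extended as a toric function. On its support $\rho>\rho_*$, so that $K_c$ does not affect Steps 1 and 2.

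Consider the solution of (3.7) for $K^0+K_c$ which is regular at $y=0$ and takes the value $(p_0,q_0)$ there. Let $\mathcal S_\mu(p_0,q_0,e,c)\in\mathbb R^8$ be the difference between its Cauchy data at $y=1$ and the data (5.6). We have to find a zero of $\mathcal S_\mu$. This map is continuous. Near $(1/16,0,0,2)$ it converges uniformly to the smooth map $\mathcal S_\infty$ associated with $K^\infty+K_c$, as is seen from the integral form of the equation.

For $e=0$ and $q=0$, the limiting equation is $\Delta p-p'^2/p=3/2$. Its regular solutions are
$$p=\Big(a+\frac{3y^2}{16a}\Big)^2,\qquad a=p_0^{1/2}.$$
For $a=1/4$ we get $p(1)=1$ and $p'(1)=3$, which agrees with (5.6) for $c=2$. Thus $\mathcal S_\infty(1/16,0,0,2)=0$.

We show that this zero is nondegenerate. By the symmetry $(q,e)\to(-q,-e)$, the linearization splits into a block in $(p_0,c)$ and a block in $(q_0,e)$. The first block is triangular and invertible, because $\partial_ap(1)\ne0$ at $a=1/4$ and the value of $p'$ in (5.6) has nonzero derivative in $c$.

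For the second block, the linearization of (3.7) is
$$\frac4y\Big(\frac{yq'}p\Big)'=-e\,\frac{p'^2}{2p^2}\,\frac d{dp}\Big(p^2\frac{dh}{dp}\Big).$$
For $e=0$ its regular solutions are constant. Along the reference solution $yp'=4p-p^{1/2}$. Two integrations by parts therefore give
$$q'(1)=-\frac e8\int(4p^{-1}-p^{-3/2})\,\frac d{dp}\Big(p^2\frac{dh}{dp}\Big)dp=\frac{3e}{32}\int p^{-3/2}h\,dp .$$
The last integral is positive, so that the second block is invertible too.

By the Brouwer degree, $\mathcal S_\mu$ has zeros converging to $(1/16,0,0,2)$. Such a zero joins the solution of Steps 1 and 2 to a regular one and defines $\Psi^i$. Since $e\to0$, (5.5) shows that the curvature of $K^0+K_c$ on the support of $K_c$ tends to that of complex hyperbolic space. Together with Lemma 3.1 this gives (1). In the stopping region $Z=Z_*+o(1)$. Part (3) and the statement on the support now follow from Step 1, Lemma 4.1 and (5.1). ∎

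## 6. The modification of the metric and the blow up solution

We fix $A$ so large that the error in Proposition 5.1, part (2), is $o(\mu^{-30})$ for $k\le30$. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $I_0=[4/3,5/3]$.

We first make the potential analytic along the interior solution. Let $K_c^\delta$ be the convolution of $K_c$ with the heat kernel of $\mathbb C^4$ at time $\delta$. It is toric and real analytic, and tends to $K_c$ with all derivatives when $\delta\to0$.

Choose a toric function $\chi_*\in C_0^\infty(N)$ which equals $1$ near $\mathrm{supp}\,K_c\cup\Psi^i([0,4/3])$ and vanishes near $\Psi^e([5/3,\infty))\cup\{0\}$. This is possible because $|Z|$ separates these two sets, by Proposition 5.1, part (3), and Lemma 4.1. Put
$$K^1=K^0+\chi_*K_c^\delta .$$
For small $\delta$, $K^1$ has negative curvature. We replace $\Psi^i$ by the regular solution for $K^0+K_c^\delta$ with the same value at $y=0$. For small $\delta$, the bounds in parts (2) and (3) of Proposition 5.1 which we use are unaffected.

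Let $\chi_0(y)$ be a smooth function equal to $1$ for $y\le4/3$ and to $0$ for $y\ge5/3$. Define $\Phi$ by (2.4), with
$$\Psi=\chi_0\Psi^i_\varepsilon+(1-\chi_0)\Psi^e_\varepsilon ,$$
where Lemma 4.2 is applied to $K^0+K_c^\delta$. For small $\varepsilon$, the defect $\mathcal E=\mathcal E_{K^1}$ vanishes for $y\notin I_0$. We denote by $\Psi^0$ and $\Phi^0$ the corresponding functions for $\varepsilon=0$.

We next choose $\Lambda'$. Let $H_j=\frac14|Z_j|\,\partial K^1/\partial|Z_j|$. It is nonnegative, because $K^1$ is radial and subharmonic in $Z_j$. We can therefore choose $\lambda_1\ge0\ge\lambda_2$, with $\lambda_1^2+\lambda_2^2=1$, such that
$$\int_0^\infty(\lambda_1H_1+\lambda_2H_2)(\Psi^0)\,y\,dy=0 .\tag{6.1}$$

The components of $\mathcal E$ tangent to $\Phi$ depend only on
$$G=\Phi^*g_{K^1},\qquad\alpha=\Phi^*\alpha_{K^1},$$
which are independent of $\theta$. Write $H=\alpha(\partial_\theta)$ and $\nu=d\alpha(\partial_y,\partial_\beta)$. For $j=\theta,y,\beta$ we have
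$$\mathcal E_j\equiv\mathcal E(\Phi_j)=d\alpha(V,\partial_j)+y^{-1}\partial_y(yG_{yj})-\tfrac12\partial_jG_{yy}.$$
Explicitly,
$$\begin{aligned}
\mathcal E_\theta&=\varepsilon\beta(yH_y-\beta H_\beta)+y^{-1}(yG_{y\theta})_y,\\
\mathcal E_y&=-H_y+\varepsilon\beta^2\nu+\tfrac12y^{-2}(y^2G_{yy})_y,\\
\mathcal E_\beta&=-H_\beta+\varepsilon\beta y\nu+y^{-1}(yG_{y\beta})_y-\tfrac12\partial_\beta G_{yy}.
\end{aligned}\tag{6.2}$$
Define three functions of $\beta$ by
$$M=\int_0^\infty Hy\,dy,\qquad W=\int_0^\infty\nu y^2dy,\qquad E=\tfrac12\int_0^\infty G_{yy}\,y\,dy .$$
Since $\Phi$ is regular at $y=0$ and decays at infinity, (6.2) gives
$$\begin{aligned}
\int\mathcal E_\theta\,y\,dy&=-\varepsilon\beta(2M+\beta M'),\\
\int\mathcal E_y\,y^2dy&=2M+\varepsilon\beta^2W,\\
\int\mathcal E_\beta\,y\,dy&=-M'+\varepsilon\beta W-E'.
\end{aligned}\tag{6.3}$$

For $\varepsilon=0$ we have $\nu=\partial_y(\lambda_1H_1+\lambda_2H_2)(\Psi^0)$, so that $W=0$ by (6.1). On $\mathbb T\times[1,2]\times[0,1]$, the derivatives of $K^0$ along $\Phi$ are bounded uniformly in $\mu$. Each derivative in $\theta$ costs at most a factor $\mu$, and this only on the small component $w$. By the choice of $A$, and taking $\delta$ and then $\varepsilon$ small, we obtain on that set
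$$\|\mathcal E\|_{C^{20}}+\|W\|_{C^{20}}\le\mu^{-3},\qquad\|\Phi-\Phi^\flat\|_{C^{20}}=o(1),\tag{6.4}$$
where $\Phi^\flat=(e^{i\theta\Lambda+i\beta\Lambda'}cZ^\flat(y),0)$. We may also assume that $K^1-K^0$ is $O(\mu^{-3})$ in $C^{30}$ on a fixed neighbourhood of the range of $\Phi^\flat$ over that set.

We first solve the tangential equations.

**Lemma 6.1.** *There exist a smooth symmetric tensor $\widetilde G$ and a smooth one form $\widetilde\alpha$, independent of $\theta$ and supported in $y\in I_0$, such that the expressions (6.2) vanish for $(G+\widetilde G,\alpha+\widetilde\alpha)$ and $0\le\beta\le1$. Both are $O(\mu^{-3})$ in $C^{17}$.*

**Proof.** Fix $\varphi\in C_0^\infty((4/3,5/3))$ with $\int\varphi\,y\,dy=1$ and $\int\varphi\,y^{-1}dy=0$. We make three successive changes. After each of them we keep the notation (6.2) for the new quantities, and (6.3) remains valid.

First add $-M\varphi$ to $H$ and $-W\varphi/y$ to $\nu$. The latter is achieved by adding $y^{-1}\varphi\int_0^\beta W$ to $\alpha(\partial_y)$. Now $M=W=0$, and therefore $\int\mathcal E_y\,y^2dy=0$. Adding $-2y^{-2}\int_0^y\eta^2\mathcal E_y\,d\eta$ to $G_{yy}$ then gives $\mathcal E_y=0$.

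Second, with $f(\beta)=E(0)-E(\beta)$, add $2f\varphi$ to $G_{yy}$, and add
$$f\,\Big(\varphi-2\int_y^\infty\varphi\,\eta^{-1}d\eta\Big)$$
to $H$. This preserves $\mathcal E_y=0$ and $M=W=0$, and it makes $E$ constant.

By (6.3) we now have $\int\mathcal E_\theta\,y\,dy=\int\mathcal E_\beta\,y\,dy=0$. Third, add $-y^{-1}\int_0^y\eta\,\mathcal E_j\,d\eta$ to $G_{yj}$ for $j=\theta,\beta$. All three expressions (6.2) then vanish.

Every correction is supported in $y\in I_0$. The second identity of (6.3) bounds the original $M$ in terms of $\mathcal E$ and $W$. After the first change, the third identity bounds $E'$. The estimate follows from (6.4). ∎

We now realize those corrections by a potential and remove the other components of the defect.

**Lemma 6.2.** *For large $\mu$ there exists $k\in C_0^\infty(N)$ such that $\mathcal E_{K^1+k}=0$ for all $\theta$, all $y$ and $0\le\beta\le1$. It satisfies $\|k\|_{C^4}=O(\mu^{-3})$. Its support lies in a small neighbourhood of $\Phi^\flat(\mathbb T\times I_0\times[-1,2])$, of radius independent of $\mu$, on which $\rho\le1$.*

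**Proof.** We first check that $\Phi^\flat$ is a totally real embedding of $\mathbb T\times[1,2]\times[-1,2]$. It is injective, because $|Z|$ determines $y$, then $\arg Z_3$ determines $\theta$, and then $Z_1,Z_2$ determine $\beta$.

Divide the $j$-th components of its three partial derivatives by $\Lambda_jZ_j$. Up to nonzero constant factors we obtain the vectors
$$(1,1,1),\qquad\Big(\frac{\mathcal K_1(\Lambda_j^{1/2}y)}{\Lambda_j^{1/2}\,\mathcal K_0(\Lambda_j^{1/2}y)}\Big)_{j=1,2,3},\qquad(\lambda_1/9,\lambda_2/4,0).$$
The second vector is strictly monotone in $j$. The third is neither constant nor strictly monotone, since $\lambda_1\ge0\ge\lambda_2$. The three vectors are therefore linearly independent. As $c$ and $\Lambda'$ range over compact sets, these properties are uniform in $\mu$.

We use Seeley's theorem [19]: there is a linear extension operator from $C^\infty([0,1])$ to $C_0^\infty((-1/2,3/2))$ which is bounded in every $C^l$ norm. Applying it to $\Phi-\Phi^0$, we extend $\Phi$ to $-1\le\beta\le2$. By (6.4), the result is a totally real embedding on $\mathbb T\times[1,2]\times[-1,2]$. Let $\Sigma$ be its image, and let $\pi$ be the Euclidean projection onto $\Sigma$, which is defined on a tube of uniform radius.

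Every coefficient below is computed for $0\le\beta\le1$, extended in $\beta$ by the same operator, and then composed with $\pi$. For a field of covectors $\ell$ along $\Sigma$, we put
$$\widehat\ell(\zeta)=\ell(\pi\zeta)\,(\zeta-\pi\zeta).$$
This function vanishes on $\Sigma$. Its differential there is $\ell$, provided $\ell$ annihilates $T\Sigma$. Let $\ell_j$, $j=\theta,y,\beta$, be the covectors which annihilate $T\Sigma$ and the orthogonal complement of $T\Sigma\oplus JT\Sigma$, and which satisfy $\ell_j(J\Phi_l)=\delta_{jl}$.

Define
$$k_1=-4\sum_j\widetilde\alpha_j\,\widehat\ell_j,\qquad k_2=2\sum_{j,l}\big(\widetilde G-\Phi^*g_{k_1}\big)_{jl}\;\widehat\ell_j\,\widehat\ell_l .$$
By (2.1), $\Phi^*\alpha_{k_1+k_2}=\widetilde\alpha$ and $\Phi^*g_{k_1+k_2}=\widetilde G$. By Lemma 6.1 and linearity in the potential, the covector $\mathcal D=\mathcal E_{K^1+k_1+k_2}$ annihilates $T\Sigma$ for $0\le\beta\le1$. It is supported in $y\in I_0$. Finally put
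$$k_3=4\,\widehat\ell_y^{\;2}\,\widehat{\mathcal D}-\tfrac83\,\mathcal D(J\Phi_y)\,\widehat\ell_y^{\;3}.$$

This function vanishes to third order on $\Sigma$, so that only the last term of (2.3) contributes to $\mathcal E_{k_3}$. Furthermore $D^3k_3$ vanishes on $\Sigma$ when one of its arguments is tangent. Using $X^a\partial_a=\frac12(D_X-iD_{JX})$, we find
$$\mathcal E_{k_3}(Y)=-\tfrac18\,D^3k_3(J\Phi_y,J\Phi_y,Y)=-\mathcal D(Y).$$

Let $k$ be $k_1+k_2+k_3$, multiplied by a fixed cut off function of $|\zeta-\pi\zeta|$ which equals $1$ near zero. Then $\mathcal E_{K^1+k}=0$ for $1\le y\le2$. The function $k$ is smooth. Its norm in $C^4$ involves at most nine derivatives of $(\widetilde G,\widetilde\alpha)$ and of $\mathcal E$, and at most twelve of $\Phi$. It is therefore $O(\mu^{-3})$.

For $y\le1$ we have $|Z|\ge c|Z^\flat(1)|-o(1)$ along $\Phi$, and for $y\ge2$ we have $|Z|\le c|Z^\flat(2)|+o(1)$. Since $|Z^\flat|$ is strictly decreasing, a sufficiently thin fixed tube over $y\in I_0$ avoids those parts of the range of $\Phi$. There $k$ vanishes and $\mathcal E_{K^1}=0$. ∎

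**Proof of Proposition 2.1.** Let $K=K^1+k$ and $g=g_K$. On the support of $k$, $K-K^0$ is $O(\mu^{-3})$ in $C^4$, while the sectional curvature of $g^0$ is at most $-C^{-1}\mu^{-2}$ by Lemma 3.1. For large $\mu$, $g$ is therefore a Kähler metric of negative sectional curvature there. Elsewhere it is the metric of $K^1$, whose curvature is negative. Outside a compact set $g=g^0$. Completeness and part (1) now follow from Lemma 3.1.

By Lemma 6.2, the function $u$ defined by (2.2) solves (1.1) on $[-\varepsilon,0)\times\mathbb R^2$. It has the form stated in part (2), with
$$Q(x,b)=e^{i(b/\varepsilon)\Lambda'}\,\Psi(|x|,b/\varepsilon).$$
Smoothness and decay of $Q$ follow from Lemmas 4.1 and 4.2, and $Q(\cdot,0)$ is not constant by (6.4). The statements on $\nabla u$ and on the energy density follow by the change of variables $x\to|t|x$.

Finally $V=\partial_\theta$ at $\beta=0$. The equation $\mathcal E_K=0$ at $\beta=0$ thus says that $\Phi(t,|x|,0)=e^{it\Lambda}Q(x,0)$ solves (1.1). This proves part (3). ∎
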